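\documentclass[11pt,oneside]{amsbook}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
\newcommand{\TT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\title{Classification of holonomic $\Dc$-modules\\ by representations of quivers}
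\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\chapter*{Introduction}

The holonomic $\Dc$-modules on a smooth complex algebraic variety $X$ form an abelian category $\Hol(X)$, whose regular objects correspond to the perverse sheaves of \cite{BBD}. A.~D'Agnolo and M.~Kashiwara \cite{DK} extended the Riemann--Hilbert correspondence to the irregular objects, with values in enhanced ind-sheaves. In both cases the topological side lives inside a derived category. Once the singularities are prescribed, one would like to replace it by finitely many vector spaces and linear maps, subject to finitely many equations.

For regular modules much is known. A.~Galligo, M.~Granger and Ph.~Maisonobe \cite{GGM} treated the normal crossing in $\CC^n$. D.~Dupont \cite{Du} made their result into an equivalence of stacks and glued it over smooth toric varieties and generic line arrangements. M.~Kapranov and V.~Schechtman \cite{KS} treated real hyperplane arrangements. On the general side, R.~MacPherson and K.~Vilonen \cite{MV} built perverse sheaves one stratum at a time, and with S.~Gelfand \cite{GMV} they obtained general existence results for quiver descriptions by microlocal methods.

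For irregular modules, such descriptions are classical on curves \cite{Ma,Bo2}. In higher dimension, T.~Mochizuki \cite{Mo1} and C.~Sabbah \cite{Sa} classify flat bundles with good formal structure by Stokes filtrations, and \cite[\S3.1.5]{Mo2} describes good holonomic modules locally by diagrams of $\Dc$-modules. M.~Porta and J.-B.~Teyssier \cite{PT} prove that the Stokes data of good flat bundles form a derived category of finite type and a geometric stack, and E.~Lampetti \cite{La} constructs good moduli spaces. Recently T.~Mochizuki \cite{Mo3} proved that, on a projective variety, the holonomic modules with bounded characteristic cycle form a bounded family. These results do not present the abelian categories by finite quivers. To our knowledge, no general presentation of this kind was available beyond curves.

Our aim is to obtain one in every dimension, for arbitrary supports and arbitrary irregular singularities. For flat bundles $F$ and $F_0$, write $F\preceq F_0$ if, on every punctured curve, each exponential factor of $F$ is also one of $F_0$. An \emph{irregular stratification} $\Sc$ is a stratification of a closed subvariety of $X$, with a flat bundle $F_S$ on each stratum $S$. Let $\Hol_\Sc(X)$ be the category of holonomic modules whose composition factors are minimal extensions of flat bundles $F\preceq F_S$. As in the regular case, the strata must be compatible with one another. We call $\Sc$ \emph{Whitney} if microlocalization produces no new stratum and no new exponential factor on a stratum (Definition \ref{whitney}).

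\begin{thm}\label{main}
Let $X$ be a smooth complex algebraic variety.
\begin{enumerate}
\item Every irregular stratification of $X$ has a Whitney refinement.
\item If $\Sc$ is Whitney, then $\Hol_\Sc(X)$ is equivalent to the category of finite-dimensional representations of a finite quiver, with finitely many relations of degree at most two and with integer coefficients.
\end{enumerate}
\end{thm}

Every holonomic module belongs to such a category. The quiver is a star with two opposite arrows on each branch. A representation amounts to a vector space $H$ with finitely many decompositions $H=\bigoplus_a H_{\sigma a}$, such that certain prescribed composites $H_{\sigma a}\to H\to H_{\tau b}$ vanish. A Whitney stratification in the usual sense, with all $F_S$ trivial, needs no refinement, so the theorem includes perverse sheaves. The quiver is read off from a resolution of turning points and a triangulation. It is neither canonical nor minimal.

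Chapter 1 fixes notation and recalls what we need about formal structures and microlocalization.

Chapter 2 treats one special case, to which everything will be reduced.

\begin{thm}\label{intro2}
Let $E_0$ be a flat bundle on $\CC^N$. The flat bundles $E\preceq E_0$ are classified by the representations of the quiver with relations of Definition \ref{quiver}.
\end{thm}

Stokes filtrations have no preferred splitting in several variables. We choose one by restricting to finitely many curves, on which we use P.~Boalch's characterization \cite{Bo2} of the Stokes decompositions.

Chapter 3 concerns the Fourier transform. After a twist by a general Gaussian, the Fourier transform of any holonomic module on $\CC^N$ is a flat bundle on all of $\CC^N$. We determine which properties of the module can be read from the exponential factors of this bundle. In one variable, moving the singularities to infinity by a linear symplectic transformation is a familiar device \cite{Ma,Bo1}, and so is the link between stationary phase and microlocalization \cite{Ma,GL}.

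Chapter 4 proves Theorem \ref{main}. Instead of gluing local descriptions, we use Jouanolou's device and a Veronese embedding to place all of $\Hol(X)$ inside the modules over one Weyl algebra.

Chapter 5 gives two applications. The first recovers the regular case. The second concerns moduli: the holonomic modules with given exponential factors and multiplicities along all curves are the orbits of a reductive group on an affine scheme of finite type over $\ZZ$. The semisimple ones are therefore the points of an affine variety, and only finitely many are rigid.

\chapter{Definitions and notation}

This chapter collects our conventions, the published results that we use, and two preliminary lemmas. Varieties are separated and defined over $\CC$, and smooth varieties are connected. All $\Dc$-modules are algebraic; for their operations we refer to \cite{HTT}.

\section{Quivers}

A \emph{relation} on a quiver is a $\ZZ$-linear combination of paths with the same source and target. Representations are complex and finite-dimensional.

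\begin{Def}
A \emph{quiver category} is a $\CC$-linear category together with an equivalence to the category of representations of a finite quiver satisfying finitely many relations, each involving only paths of length at most two.
\end{Def}

Every object of a quiver category thus has a dimension vector.

\section{Exponents}

A \emph{flat bundle} is an algebraic vector bundle with an integrable connection. We write $e^f=(\Oc,d+df)$. If $F$ is a flat bundle on a smooth locally closed subvariety $S\subset X$, we write $L(S,F)$ for its minimal extension to $X$.

An \emph{arc} of $X$ is a morphism $\gamma:C\to X$ from a smooth curve, possibly constant, together with a point $c$ of the smooth completion of $C$. If $\gamma$ extends to $c$ with values in a variety containing $X$, the image of $c$ is the \emph{centre} of the arc. Let $t$ be a local parameter at $c$ and let $F$ be a flat bundle on $X$. By the Hukuhara--Levelt--Turrittin theorem, $\gamma^*F$ becomes over some $\CC((t^{1/h}))$ a sum $\bigoplus e^\varphi\otimes R_\varphi$, where the $\varphi$ are distinct polar parts and the $R_\varphi$ are regular and nonzero. The $\varphi$ are the \emph{exponents} of $F$ along $\gamma$. We put $m_F(\gamma,\varphi)=\rk R_\varphi$, and $m_F(\gamma,\varphi)=0$ if $\varphi$ is not an exponent.

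\begin{Def}
The \emph{multiplicity function} $m_M(\gamma,\varphi)$ of a holonomic module $M$ is the alternating sum of the multiplicities of $\varphi$ in the modules $H^k(L\gamma^*M)$, which are flat bundles on a dense open subset of $C$.
\end{Def}

This function is additive in exact sequences.

\begin{Def}
Let $F$ and $F_0$ be flat bundles on $X$. We say that $F$ is \emph{dominated} by $F_0$, and write $F\preceq F_0$, if along every arc each exponent of $F$ is an exponent of $F_0$. These bundles $F$ form a Serre subcategory $\Conn(F_0)$ of $\Hol(X)$.
\end{Def}

Domination is preserved by inverse images, and by tensoring both sides with a flat bundle. A flat bundle is regular exactly when it is dominated by $\Oc$. We shall also use the local form of Deligne's curve criterion \cite{De}, combined with the stability of analytic regularity under proper direct images and inverse images:

\begin{itemize}
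\item[(R)] If $F$ has no nonzero exponent along the arcs of $S$ with centre in $X$, then $L(S,F)^{\rm an}$ is regular on $X^{\rm an}$. If $M^{\rm an}$ is regular, then $m_M(\gamma,\varphi)=0$ whenever $\varphi\neq0$ and $\gamma$ has its centre in $X$.
\end{itemize}

\section{Good compactifications}

Let $\overline U$ be a smooth compactification of a smooth variety $U$, whose boundary $D$ has simple normal crossings. Near $p\in D$, write $D=\{x_1\cdots x_k=0\}$. A flat bundle $F$ on $U$ is \emph{good} at $p$ if, after extracting roots of $x_1,\dots,x_k$, its formal completion at $p$ is a sum
\[
\bigoplus_{a\in I_p(F)}e^a\otimes R_a .
\]
Here the $R_a$ are regular and nonzero, and the \emph{irregular values} $a$ are meromorphic germs modulo holomorphic ones, subject to two conditions:
\begin{enumerate}
\item[(i)] each nonzero $a$, and each nonzero difference $a-b$, is a unit divided by a monomial in these roots;
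\item[(ii)] these monomials are totally ordered by divisibility.
\end{enumerate}
Let $\widetilde U\to\overline U$ be the real oriented blow-up along the components of $D$, and let $\partial$ be its boundary. We use the following results.

\begin{itemize}
\item[(G1)] Every flat bundle is good at all points of some compactification, which can be taken to dominate any given one \cite{Ke2,Mo1}. See \cite{Ke3} for the comparison between the two notions of goodness.
\item[(G2)] The irregular values at $p$ are convergent. With their multiplicities, they induce the irregular values at nearby points and the exponents along the arcs with centre $p$ \cite[Chapter 11]{Sa}, \cite{Mo1}.
\item[(G3)] Suppose that the irregularities of $F$ and of $\operatorname{End}F$ along the monomial valuations centred at $p$ are linear functions of the weights. Then $F$ has at $p$ a decomposition as above satisfying (i) \cite[Theorem 4.4.2]{Ke1}.
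\item[(G4)] If $F$ is good, its de Rham cohomology is the cohomology of the sheaf on $\widetilde U$ of horizontal sections of moderate growth. This sheaf is $\mathbb R$-constructible. Its stalk at $\theta\in\partial$ has dimension $\sum\rk R_a$, the sum being over the $a$ such that $e^{-a}$ is bounded near $\theta$ \cite{Hi}, \cite[Chapter 12]{Sa}.
\end{itemize}

By (i), distinct irregular values at $p$ remain distinct on every arc with centre $p$. So if $F\oplus F_0$ has a decomposition satisfying (i), the inclusion $I_p(F)\subset I_p(F_0)$ can be tested on any single arc with centre $p$.

\begin{lem}\label{dom}
Let $F$ and $F_0$ be flat bundles on $U$.
\begin{enumerate}
\item If $f:U'\to U$ is dominant and $f^*F\preceq f^*F_0$, then $F\preceq F_0$.
\item Suppose that $F_0$ is good on $\overline U$ and $F\preceq F_0$. Then $F$ is good on $\overline U$, and $I_p(F)\subset I_p(F_0)$ for all $p\in D$.
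\item The functions $m_F$, for $F\preceq F_0$, generate a finitely generated group.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a good compactification for $F\oplus F_0$. Each boundary point $p$ is the centre of an arc contained in $f(U')$. After shrinking the curve and passing to a finite cover, this arc lifts to $U'$. Hence $I_p(F)\subset I_p(F_0)$, and (G2) applies. Along arcs with centre in $U$, one only needs that $F\ne0$ implies $F_0\ne0$.

(2) Fix $p$, and pass to a ramified chart in which $I_p(F_0)$ is unramified. Let $\pi$ be a modification of this chart along the boundary on which $F\oplus F_0$ is good. At every point $p'$ of $\pi^{-1}(p)$, the elements of $I_p(F_0)$ remain distinct, and they include the irregular values of $F$. By (G2), the multiplicity of each of them in $F$ is a locally constant function of $p'\in\pi^{-1}(p)$. This fibre is connected. So there are integers $n_a$ such that, along every arc $\gamma$ with centre $p$, the exponents of $F$ are the $\gamma^*a$, $a\in I_p(F_0)$, with multiplicities $n_a$.

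The irregularity along a divisor is computed on a general transverse arc. It follows from (i) that $F\oplus F_0$ satisfies the hypothesis of (G3). Testing on one arc now gives $I_p(F)\subset I_p(F_0)$, and (ii) is inherited from $F_0$.

(3) By (2), all these bundles are good on one compactification. By (G2) and the compactness of $D$, the function $m_F$ depends linearly on the rank of $F$ and on its multiplicities at finitely many points.
\end{proof}

By (1), domination makes sense for flat bundles that are only defined on dense open subsets. We use it in this way without further comment.

Write $\chi(X,M)$ for the Euler characteristic of the de Rham cohomology of $M$. The next lemma is the analogue of a theorem of Deligne on \'etale sheaves \cite{Il}.

\begin{lem}\label{chi}
Let $M_i$ be holonomic modules on $X$ and $n_i$ integers. If $\sum n_im_{M_i}=0$, then $\sum n_i\chi(X,M_i)=0$.
\end{lem}

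\begin{proof}
Partition $X$ into smooth subvarieties on which the derived inverse images of the $M_i$ have flat cohomology. The Euler characteristic is additive over this partition, with signs given by the codimensions. It is therefore enough to treat two flat bundles $F,F'$ with $m_F=m_{F'}$. On a good compactification for $F\oplus F'$ they have the same irregular values and multiplicities. The two sheaves of (G4) then have stalks of the same dimension everywhere, so they have the same Euler characteristic.
\end{proof}

\section{Microlocalization}\label{micro}

Let $Z\subset X$ be closed and irreducible, and let $T^*_ZX$ be its conormal variety. On an affine neighbourhood of the generic point of $Z$, choose \'etale coordinates $(w,t)$ with $Z=\{t=0\}$. Let $V_k\Dc$ be generated over $\Oc$ by the operators $t^\alpha\partial_t^\beta\partial_w^\kappa$ with $|\beta|-|\alpha|\le k$. The Kashiwara--Malgrange filtration $V_\bullet M$ of a holonomic module is a good filtration over $V_\bullet\Dc$, and $\gr^VM$ is a holonomic module on the normal bundle \cite{Ka}.

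Its Fourier transform is the same vector space, seen as a $\Dc$-module on the conormal bundle: the fibre coordinate $\tau_i$ acts as $\partial_{t_i}$, and $\partial_{\tau_i}$ acts as $-t_i$. On a dense open subset of $T^*_ZX$ it is a flat bundle, which we denote by $\mu_Z(M)$. The following properties are standard \cite{Ka,Br,Gi}.

\begin{itemize}
\item[(M1)] The functor $\mu_Z$ is exact. If $\mu_Z(M)\neq0$, then $T^*_ZX$ is a component of the characteristic variety $\Ch M$. The converse holds if $M^{\rm an}$ is regular near a general point of $Z$.
\item[(M2)] If $M$ is the direct image of a flat bundle $F$ on $Z$ near the generic point of $Z$, then $\mu_Z(M)$ is the inverse image of $F$. In particular $\mu_Z(M)\ne0$ when $Z$ is a component of the support of $M$.
\item[(M3)] For $f\in\Oc(X)$, we have $\mu_Z(M\otimes e^f)=\mu_Z(M)\otimes e^{f|_Z}$.
\item[(M4)] Let $\pi:Y\to X$ be smooth and surjective with connected fibres, and let $i:Y\to W$ be a closed embedding in a smooth variety. Put $Z'=\pi^{-1}(Z)$. Then $\mu_{Z'}(i_+\pi^*M)$ is the inverse image of $\mu_Z(M)$ under the dominant rational map from $T^*_{Z'}W$ to $T^*_ZX$.
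\item[(M5)] If $M$ is regular, so is $\mu_Z(M)$.
\end{itemize}

Properties (M2)--(M4) are immediate in adapted \'etale coordinates. By Lemma \ref{dom}(1), this local form is all that we need.

\chapter{The category of flat bundles on $\CC^N$}

In this chapter we fix a flat bundle $E_0$ on $U=\CC^N$, with $N\ge1$, and a projective compactification on which it is good. We recall two known results and then construct a quiver that describes $\Conn(E_0)$.

\section{Results of Mochizuki, Sabbah and Boalch}

For $\theta\in\partial$, let $I_\theta$ be the set of irregular values of $E_0$, seen as functions near $\theta$ modulo bounded ones. Put $a\le_\theta b$ if $e^{b-a}$ is bounded near $\theta$. The sets $I_\theta$ are the stalks of a subanalytically constructible sheaf $I$ of finite ordered sets. For $\theta'$ near $\theta$, the restriction $I_\theta\to I_{\theta'}$ is surjective and order preserving.

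\begin{Def}
A \emph{Stokes structure} on a finite-dimensional vector space $H$ is a family of subspaces $H^\theta_{\le b}$, for $\theta\in\partial$ and $b\in I_\theta$, with the following property. For each $\theta$ there is a decomposition $H=\bigoplus_{a\in I_\theta}H_a$ such that
\[
H^{\theta'}_{\le b}=\bigoplus_{a\le_{\theta'}b}H_a
\]
for all $\theta'$ near $\theta$ and all $b\in I_{\theta'}$. The summands may be zero. Morphisms are the linear maps that preserve all the subspaces.
\end{Def}

When this equality holds for a given $\theta'$ and all $b$, we say that the decomposition \emph{splits} the structure at $\theta'$.

Since $\CC^N$ is simply connected, the horizontal sections of a flat bundle form a constant local system, that is, a vector space $H$. Let $H^\theta_{\le b}$ consist of the sections $h$ such that $e^bh$ has moderate growth near $\theta$. The Riemann--Hilbert theorem of \cite[Chapter 4]{Mo1} and \cite[Theorem 12.16]{Sa}, together with GAGA, says that this functor is an equivalence from good flat bundles with irregular values in $I$ to Stokes structures. By Lemma \ref{dom}(2) and (G2), we can state it as follows.

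\begin{thm}[Mochizuki, Sabbah]\label{RH}
The category $\Conn(E_0)$ is equivalent to the category of Stokes structures.
\end{thm}

Now consider a Stokes structure in one variable, so that the boundary is a circle. Write $b\lhd_s a$ if $e^{a-b}$ has maximal decay in the direction $s$, meaning that the leading term of $a-b$ is real and negative there. A direction is \emph{singular} if such a pair exists.

\begin{thm}[{Boalch \cite[Theorem 1.1]{Bo2}}]\label{boalch}
A Stokes structure on a circle has a unique family of decompositions, one on each component of the complement of the singular directions, such that:
\begin{itemize}
\item each decomposition splits the structure along its component;
\item at a singular direction $s$, the two adjacent decompositions give the same subspaces $H_a\oplus\bigoplus_{b\lhd_sa}H_b$.
\end{itemize}
\end{thm}

We call these decompositions \emph{canonical}.

\medskip\noindent\textbf{Remarks.}
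(1) In \cite{Bo2} the splitting is stated only where the order is total. It then holds on the whole closed interval. Indeed, the order and the filtration at any direction $s$ are the intersections of those on the two sides of $s$, and $\lhd_s$ is contained in both neighbouring orders.

(2) Every morphism $f:H\to H'$ preserves the canonical decompositions. To see this, apply uniqueness to the automorphism $(h,h')\mapsto(h,h'+fh)$ of $H\oplus H'$.

\section{Definition of the quiver}

Choose a finite triangulation of $\partial$ such that $I$, with its order, is constant on each open simplex. If $\theta$ lies in the open star of a vertex $\nu$, we have a surjective order preserving map $I_\nu\to I_\theta$.

Let $\nu$ be a vertex, lying over $p\in D$, with arguments $(\theta_1,\dots,\theta_k)$ in coordinates centred at $p$. Consider the arc given by $x_i=e^{\sqrt{-1}\,\theta_i}t$ for $i\le k$ and $x_i=0$ for $i>k$. Its circle of directions is the loop
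\[
\lambda_\nu(s)=(p;\theta_1+s,\dots,\theta_k+s),\qquad 0\le s\le2\pi .
\]
By condition (i), $I$ is locally constant along this loop as a sheaf of sets, and its order is that of the exponents on the arc. Hence every Stokes structure restricts along $\lambda_\nu$ to a Stokes structure in one variable. Choose a subdivision $0=s_0<\dots<s_\ell=2\pi$, with $\ell\ge2$, that contains the singular directions of this arc.

A \emph{sector} is a pair $\sigma=(\nu,j)$ with $0\le j<\ell$. We put $I_\sigma=I_\nu$. A \emph{point} of $\sigma$ is a pair $(\theta,\kappa)$, with $\kappa:I_\sigma\to I_\theta$, of one of two kinds:
\begin{itemize}
\item $\theta=\lambda_\nu(s)$ with $s_j\le s\le s_{j+1}$, and $\kappa$ is the transport along $[0,s]$;
\item $j=0$, $\theta$ lies in the open star of $\nu$, and $\kappa$ is the restriction map.
\end{itemize}

\begin{Def}\label{quiver}
The quiver $Q(E_0)$ has a central vertex, and one vertex $(\sigma,a)$ for each sector $\sigma$ and each $a\in I_\sigma$. It has arrows
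\[
u_{\sigma a}:H\longrightarrow H_{\sigma a},\qquad v_{\sigma a}:H_{\sigma a}\longrightarrow H,
\]
where $H$ is the space at the central vertex. The relations are the following.
\begin{enumerate}
\item[(a)] For each $\sigma$, we have $u_{\sigma b}v_{\sigma a}=\delta_{ab}$ and $\sum_av_{\sigma a}u_{\sigma a}=1$.
\item[(b)] We have $u_{\tau b}v_{\sigma a}=0$ if $\sigma$ has a point $(\theta,\kappa)$ and $\tau$ has a point $(\theta,\kappa')$ such that $\kappa'(b)\not\le_\theta\kappa(a)$.
\item[(c)] Let $\sigma$ and $\tau$ be sectors of one loop $\lambda_\nu$ that are cyclically adjacent at $s$, in either order, and identify $I_\sigma$ and $I_\tau$ with $I_{\lambda_\nu(s)}$. Then $u_{\tau b}v_{\sigma a}=0$ unless $b=a$ or $b\lhd_sa$.
\end{enumerate}
\end{Def}

There are finitely many relations, because there are finitely many paths of length two.

\begin{thm}\label{flat}
The category $\Conn(E_0)$ is equivalent to the category of representations of $Q(E_0)$ satisfying {\rm(a)}, {\rm(b)} and {\rm(c)}. The dimension vectors of its objects satisfy the same linear relations as their multiplicity functions.
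\end{thm}

\begin{proof}
We use Theorem \ref{RH}. Relation (a) says that each sector gives a decomposition $H=\bigoplus_aH_{\sigma a}$. A point $(\theta,\kappa)$ of $\sigma$ then gives a filtration of $H$ by the subspaces $\bigoplus_{\kappa(a)\le_\theta b}H_{\sigma a}$. Relation (b), applied in both orders, says that this filtration depends only on $\theta$. Relation (c) is the second condition of Theorem \ref{boalch}; at a nonsingular direction it says that the two decompositions coincide.

Start from a Stokes structure. Attach to $(\nu,j)$ the canonical decomposition on the interval $(s_j,s_{j+1})$ of the loop $\lambda_\nu$. Relations (a) and (c) hold, and the decomposition splits the structure at the points of the first kind. In particular the decomposition of $(\nu,0)$ splits it at $\nu$. For $\theta$ near $\nu$ we have
\[
H^\theta_{\le b}=\sum_{a\le_\theta b}H^\nu_{\le a},
\]
and the set of $a\in I_\nu$ in this sum is stable under passing to smaller elements. So the decomposition splits the structure near $\nu$. By definition, a Stokes structure is locally constant wherever $I$ and its order are, hence on each open simplex. The decomposition therefore splits it on the whole open star. This proves (b). The construction is functorial by Remark (2).

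Conversely, start from a representation. The open stars cover $\partial$, so the sectors $(\nu,0)$ define a Stokes structure, which is well defined by (b). Again by (b), the decomposition of $(\nu,j)$ splits it along the corresponding interval. By (c) and the uniqueness in Theorem \ref{boalch}, these are its canonical decompositions. The two functors are thus quasi-inverse.

Each entry of the dimension vector of $E$ is a value of $m_E$. Conversely, by (G2), each value of $m_E$ is a sum of entries, chosen independently of $E$.
\end{proof}

This proves Theorem \ref{intro2}.

\medskip\noindent\textbf{Example.}
Let $N=1$ and $E_0=\Oc\oplus e^{-y^2/2}$. All the loops are the same circle, which has four singular directions. At each of them one of the two summands is preserved. A representation therefore amounts to four subspaces $H_i\subset H$, for $i\in\ZZ/4$, with $H=H_i\oplus H_{i+1}$. Write $H_3$ as the graph of $u:H_1\to H_2$, and $H_4$ as the graph of $-v:H_2\to H_1$. The remaining condition is that $1+vu$ be invertible. This is the quiver of \cite{GGM} in dimension one, for a reason explained in Chapter 5.

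\chapter{The Fourier transform}

Let $W=\CC^N$ have coordinates $x_j$, and let $W^*$ have the dual coordinates $y_j$. We identify $\Dc_W$-modules with modules over the Weyl algebra. The Fourier transform $\widehat M$ is the space $M$, on which $y_j$ acts as $\partial_{x_j}$ and $\nabla_j=\partial_{y_j}$ acts as $-x_j$. It is also the integral transform of $M$ with kernel $e^{-\langle x,y\rangle}$ \cite{Ma}.

We first show that multiplicity functions decide whether $\widehat M$ is a flat bundle. We then study $\widehat M$ at the generic point of the hyperplane at infinity, where we recover the microlocalizations of $M$.

\section{Multiplicity functions}

\begin{prop}\label{num}
Let $M_i$ be holonomic modules on $W$. Then $\sum n_im_{M_i}=0$ if and only if $\sum n_im_{\widehat M_i}=0$.
\end{prop}

\begin{proof}
By Fourier inversion it is enough to prove one implication. Suppose that the virtual module $M=\sum n_iM_i$ has $m_M=0$. Let $\gamma:C\to W^*$ be an arc, with marked point $c$. After shrinking $C$, we may regard $F=L\gamma^*\widehat M$ as a virtual flat bundle on an affine curve. For $g\in\Oc(C)$, base change and the projection formula give
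\[
\chi(C,F\otimes e^g)=\pm\chi\bigl(W\times C,\ \mathrm{pr}_1^*M\otimes e^{g-\langle x,\gamma\rangle}\bigr).
\]
The virtual module on the right has multiplicity function zero, so both sides vanish by Lemma \ref{chi}. This remains true if we shrink $C$ or replace it by a finite cover.

Deligne's index formula \cite{De} expresses the left side, up to sign, as $\rk F\cdot\chi_{\rm top}(C)$ minus the sum of the irregularities at the punctures. Removing one more point shows that $\rk F=0$.

We may assume that the exponents at $c$ are unramified, and that $c$ is one of at least two punctures. By Riemann--Roch, we can give $g$ any polar part $\psi$ at $c$, and poles at the other punctures of higher order than all the exponents there. Each of these other punctures then contributes a multiple of $\rk F$, which is zero. Hence, with $\ord$ denoting the order of the pole,
\[
\sum_\varphi m_{\widehat M}(\gamma,\varphi)\ord(\varphi+\psi)=0\qquad\text{for every }\psi .
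\]
Compare $\psi=-\varphi_0$ with $\psi=-\varphi_0+\eta/t$, for a general $\eta\in\CC$. Only the term $\varphi=\varphi_0$ changes, and we get $m_{\widehat M}(\gamma,\varphi_0)=0$.
\end{proof}

\begin{prop}\label{smooth}
Let $E_0$ be a flat bundle on $W^*$, and let $E$ be a holonomic module on $W^*$. If $m_E$ is an integer combination of multiplicity functions of objects of $\Conn(E_0)$, then $E$ belongs to $\Conn(E_0)$.
\end{prop}

\begin{proof}
It suffices to show that $E$ is a flat bundle. We know that $m_E(\gamma,\varphi)=0$ when $\varphi\ne0$ and $\gamma$ has its centre in $W^*$.

Suppose that some composition factors of $E$ have an irregular analytification. Choose one of them whose support $Z$ has maximal dimension. Let $S$ be a dense open subset of $Z$ which avoids the supports of these factors other than $Z$, and on which those with support $Z$ are flat bundles. By (R), one of these bundles has an exponent $\varphi\ne0$ along an arc $\gamma$ of $S$ with centre in $W^*$. The factors with regular analytification contribute nothing to $m_E(\gamma,\varphi)$. The remaining contributions come from factors with support $Z$, and all have the same sign. So $m_E(\gamma,\varphi)\neq0$, a contradiction.

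Thus $E^{\rm an}$ is regular. Constant arcs show that the Euler characteristic of its derived fibres is constant. By Kashiwara's index theorem \cite{HTT}, its characteristic cycle is a multiple of the zero section. Hence $E$ is a flat bundle.
\end{proof}

\section{Formal structure at infinity}

Fix $\rho>1$, and let $K$ be the completion of $\CC(y)$ for the absolute value $|p|=\rho^{\deg p}$. Then $K=k((1/y_1))$, where $k=\CC(y_2/y_1,\dots,y_N/y_1)$. We consider finite extensions $K'=k'((\eps))$ with $\eps^h=1/y_1$. The derivations $\partial_j=\partial/\partial y_j$ extend to $K'$, where they have norm at most $\rho^{-1}$. The notation $O(\rho^n)$ stands for an operator of norm at most $\rho^n$.

Let $E$ be a holonomic module on $W^*$. Then $E\otimes_{\CC[y]}K'$ is a finite-dimensional space with an integrable connection. For $a\in K'$, its \emph{$a$-part} $E_a$ is the largest submodule on which $\nabla-da$ is regular. It depends only on $a$ modulo $k'[[\eps]]$. We use the Hukuhara--Levelt--Turrittin theorem with parameters \cite[\S2]{Ke1} in the following form. The $a$-part is a direct summand and an exact functor of $E$. For $K'$ large enough, $E\otimes K'$ is the sum of its parts. Each $E_a$ has a lattice stable under the logarithmic derivations of $\nabla-da$. Such a lattice defines a norm, which we call \emph{adapted}, for which
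\begin{equation}\label{adapted}
\nabla_j=\partial_ja+\delta_j,\qquad\|\delta_j\|\le\rho^{-1}.
\end{equation}

In a basis of the lattice, the form of $\nabla-da$ is congruent modulo $\eps$ to
\[
\Omega_a=A_a+B_a\,d\eps/\eps ,
\]
where $A_a$ is a matrix of differentials of $k'$ and $B_a$ is a matrix over $k'$. If $P$ is a small enough smooth affine model of $k'$, then $d+\Omega_a$ is a flat bundle on $P\times\CC^*$. We denote it by $\Res_a(E)$. Equivalently, it is the graded space $\gr E_a$ of the norm, with the operators induced by the $\delta_j$.

\begin{lem}\label{residual}
Let $E\preceq E_0$ be flat bundles on $W^*$. For every $a$ and all adapted norms, $\Res_a(E)\preceq\Res_a(E_0)$. In particular, $E_a\ne0$ implies $(E_0)_a\ne0$.
\end{lem}

\begin{proof}
By Lemma \ref{dom}(1), we may enlarge $K'$ until both modules are sums of their parts. Represent each index $a$ by a polynomial in $\eps^{-1}$ without constant term.

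The flatness of $\Omega_a$ means that $d+A_a$ is flat and that $B_a$ is a horizontal endomorphism. So $d+\Omega_a$ is an iterated extension of subquotients of $d+A_a$, twisted by complex powers of $\eps$. Its exponents along an arc of $P\times\CC^*$ are therefore those of $d+A_a$ along the projected arc.

Fix a large integer $m$. Take the union of the bases of the lattices, and approximate it by a basis of $E\otimes k'(\eps)$. If the approximation is close enough, the connection form in the new basis is
\begin{equation}\label{trunc}
\bigoplus_a\bigl(da+\Omega_a+\eps\,\Omega_a'\bigr)+\eps^m\Omega'',
\end{equation}
where $\Omega'_a$ and $\Omega''$ are matrices of logarithmic forms with coefficients in the local ring $k'[\eps]_{(\eps)}$. Do the same for $E_0$. Shrink $P$ so that these bases and formulas are valid on a punctured Zariski neighbourhood of $P\times\{0\}$, with $\Omega'_a$ and $\Omega''$ logarithmic along all of $P\times\{0\}$. We also require the leading coefficients of the nonzero differences $a-a'$ to be invertible on $P$.

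Let $\gamma$ be an arc of $P$, with local parameter $t$. For large $n$, the formula $\eps=t^n$ lifts it to an arc $\gamma_n$ of this punctured neighbourhood, and so gives an arc of $W^*$. Along $\gamma_n$, the form \eqref{trunc} has a pole of order at most $cn+O(1)$, where $c$ depends only on the indices $a$. Its last term vanishes to order at least $mn-O(1)$.

By \cite{BV}, the exponents of a system of rank $r$ with a pole of order at most $s$ are unchanged by a perturbation that vanishes to order at least $rs$. So if $m$ exceeds $c$ times the ranks of $E$ and $E_0$, we may discard $\eps^m\Omega''$ for large $n$. Now remove $da$ from each block. The pole of $\Omega_a$ along $\gamma_n$ has order bounded independently of $n$, whereas $\eps\,\Omega'_a$ vanishes to order at least $n-O(1)$. So we may discard this term too. For large $n$, the exponents of $E$ along $\gamma_n$ are thus the sums
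\[
\gamma_n^*a+\psi,\qquad\psi\text{ an exponent of }d+A_a\text{ along }\gamma,
\]
and the same holds for $E_0$.

Fix such a pair $(a,\psi)$ for $E$. Since $E\preceq E_0$, some pair $(a',\psi')$ for $E_0$ satisfies $\gamma_n^*(a-a')=\psi'-\psi$ for infinitely many $n$. If $a\ne a'$, the order of the pole on the left tends to infinity. Hence $a=a'$ and $\psi=\psi'$.
\end{proof}

We say that $E$ has \emph{order at most two} if $|\partial_ja|\le\rho$ for all $j$ whenever $E_a\ne0$.

\begin{lem}\label{gauss}
Let $M$ be a holonomic module on $W$. For a general quadratic form $q$, the Fourier transform of $M\otimes e^q$ is a flat bundle on $W^*$, of order at most two.
\end{lem}

\begin{proof}
In this transform, $y_j$ acts on $M$ as $\partial_{x_j}+\partial q/\partial x_j$. Give $M$ a good filtration for the Bernstein filtration, in which $x_j$ and $\partial_{x_j}$ have degree one. The support of $\gr M$ is a cone $\Gamma\subset\CC^{2N}$ of dimension at most $N$. For a nonzero point $(x,\xi)$, the set of $q$ with $\xi+dq(x)=0$ is empty or has codimension $N$. As $\dim\mathbb P(\Gamma)<N$, for general $q$ the symbols of the $y_j$ have no common zero on $\Gamma\setminus\{0\}$. So $\gr M$ is finite over $\CC[y]$, and hence so is $M$. The transform is therefore a flat bundle.

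Lift homogeneous generators of $\gr M$ over $\CC[y]$ to elements $m_i$, of degrees $d_i$. Then $x_jm_i=\sum_lp_{ijl}(y)m_l$ with $\deg p_{ijl}\le d_i+1-d_l$. The lattice generated by the $y_1^{-d_i}m_i$ is thus stable under $y_1^{-1}\nabla_j$, and $\nabla_j$ has spectral radius at most $\rho$. By \eqref{adapted}, this forces $|\partial_ja|\le\rho$.
\end{proof}

\begin{lem}\label{quadratic}
Let $E\preceq E_0$ be flat bundles on $W^*$, with $E_0$ of order at most two. Let $f$ be an element of the Weyl algebra of Bernstein degree at most two. If $f$ acts locally finitely on the global sections of $E_0$, then it does so on those of $E$.
\end{lem}

\begin{proof}
Choose $K'$ large and adapted norms on all the parts, and take the maximum of these norms on their sum. By Lemma \ref{residual}, $E$ also has order at most two. Write $f$ as a polynomial in $y$ and $\nabla$, and let $f_a\in K'$ be obtained by replacing $\nabla_j$ with $\partial_ja$. We have $|y_j|=\rho$, $|\partial_ja|\le\rho$ and $\|\delta_j\|\le\rho^{-1}$. Since $f$ has degree at most two, it acts on the $a$-part as $f_a+O(1)$.

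Suppose that $(E_0)_a\ne0$ and $|f_a|>1$. Some global section $e$ of $E_0$ has a nonzero component in this part, and then $\|f^ne\|$ tends to infinity. This is impossible, because the norm is bounded on any finite-dimensional $\CC$-subspace.

By Lemma \ref{residual}, it follows that $|f_a|\le1$ whenever $E_a\ne0$. So $f$ preserves every ball of $E\otimes K'$. The global sections of $E$ embed in a free $\CC[y]$-module of the same rank, and all norms on $E\otimes K'$ are equivalent. Hence each ball meets the global sections in a finite-dimensional $\CC$-subspace.
\end{proof}

\section{Stationary phase}

Let $Z\subset W$ be closed and irreducible, and put $\Lambda=T^*_ZW\subset W\times W^*$. We call $Z$ \emph{nondegenerate} if $\Lambda\to W^*$ is dominant. This holds as soon as some linear form has a nondegenerate critical point on the smooth part of $Z$.

Assume that $Z$ is nondegenerate, and let $z_j$ be the restriction of $x_j$ to $\Lambda$. The field of functions of degree zero on $\Lambda$ is $k_\Lambda=k(z_1,\dots,z_N)$, a finite extension of $k$. Put
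\[
K_\Lambda=k_\Lambda((1/y_1)),\qquad a_Z=-\sum z_jy_j .
\]
Since $\sum y_j\,dz_j=0$ on $\Lambda$, we have $\partial_ja_Z=-z_j$. Computed over $K_\Lambda$, the bundle $\Res_{a_Z}$ is a flat bundle on a dense open subset of $\Lambda$.

\begin{prop}\label{phase}
Let $Z$ be nondegenerate. There is a flat bundle $\Lc_Z$ of rank one, on a dense open subset of $\Lambda$, with the following property. For every holonomic module $M$ on $W$, there is an adapted norm for which, generically on $\Lambda$,
\[
\Res_{a_Z}(\widehat M)\simeq\mu_Z(M)\otimes\Lc_Z .
\]
\end{prop}

\begin{proof}
Let $\mathsf N(M)$ be the $a_Z$-part of $\widehat M\otimes K_\Lambda$. The Weyl algebra of $W$ acts on it: $\partial_{x_j}$ acts as $y_j$, and $x_j$ acts as $z_j-\delta_j$. Choose a polynomial $g$ such that $W^\circ=\{g\ne0\}$ meets $Z$ and carries coordinates $(w,t)$ as in \S\ref{micro}.

\emph{Step 1. The action of $V_\bullet\Dc$.}
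Fix any adapted norm. For a polynomial $f$, expanding the products of the operators $z_j-\delta_j$ gives
\begin{equation}\label{taylor}
f(x)=f(z)-\sum_j\frac{\partial f}{\partial x_j}(z)\,\delta_j+s_f+O(\rho^{-2}).
\end{equation}
Here $s_f\in\CC(\Lambda)$ is homogeneous of degree $-1$ and does not depend on $M$. Since $g(z)$ has absolute value one, $g$ is invertible on $\mathsf N(M)$. So $\Dc(W^\circ)$ acts on $\mathsf N(M)$, and a geometric series extends \eqref{taylor} to all $f\in\Oc(W^\circ)$.

Functions therefore act with norm at most $1$, the $t_i$ with norm at most $\rho^{-1}$, and vector fields with norm at most $\rho$. The field $\partial_{w_l}=\sum b_j(x)\partial_{x_j}$ is tangent to $Z$, so $\sum b_j(z)y_j=0$, and it acts with norm at most $1$. Thus $V_n\Dc(W^\circ)$ acts with norm at most $\rho^n$.

If $g$ acts locally nilpotently on $M$, then $\mathsf N(M)=0$, because the image of $M$ spans $\mathsf N(M)$. By exactness, $\mathsf N(M)=\mathsf N(M[1/g])$ for every $M$. We may thus assume that $M=M[1/g]$. As the filtration $V_\bullet M$ is good, there is a constant $C$ such that the image of $V_nM$ in $\mathsf N(M)$ lies in the ball of radius $C\rho^n$.

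\emph{Step 2. The seminorm defined by $V_\bullet M$.}
The operator $y_j$ belongs to $V_1\Dc$. On $\gr^VM$, the operators $y_j$ and $x_j$ act as the functions $y_j$ and $z_j$ on $\Lambda$. Filter $M\otimes_{\CC[y]}\CC(y)$ by declaring that $m/p$ has degree at most $n$ if $m\in V_{n+\deg p}M$. The associated graded space is the localization $\mathfrak M$ of $\gr^VM$ at the nonzero homogeneous polynomials in $y$. Since $\Lambda\to W^*$ is generically finite, this localization turns the ring of functions on $\Lambda$ into the graded field $k_\Lambda[y_1^{\pm1}]$. So $\mathfrak M$ is the graded generic fibre of $\mu_Z(M)$.

The filtration defines a seminorm, with $\|pe\|=|p|\,\|e\|$, for which each $\nabla_j$ has norm at most $1$. Extend it by continuity to $\widehat M\otimes K$, and let $\overline E$ be the quotient by the vectors of seminorm zero. Then $\overline E$ is a normed space with connection, and $\gr\overline E=\mathfrak M$. By Step 1, the projection to $\mathsf N(M)$ is continuous for the seminorm, so it kills the vectors of seminorm zero. Hence $\mathsf N(M)$ is also the $a_Z$-part of $\overline E\otimes_KK_\Lambda$.

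\emph{Step 3. The graded space of $\mathsf N(M)$.}
We have $\gr(\overline E\otimes K_\Lambda)=\mathfrak M\otimes_kk_\Lambda$, on which $x_j$ acts as $z_j\otimes1$. The algebra $k_\Lambda\otimes_kk_\Lambda$ is a product of fields, and the $z_j$ generate $k_\Lambda$. So the joint generalized eigenspace of the $x_j$ for the eigenvalues $1\otimes z_j$ is the diagonal summand $\mathfrak M$, and it is a true eigenspace.

Write $\overline E\otimes K_\Lambda=\mathsf N'\oplus\mathsf N''$, where, after extension of scalars, $\mathsf N'$ is the sum of the $a$-parts with $|\partial_ja+z_j|<1$ for all $j$, and $\mathsf N''$ is the sum of the others. Both sums are Galois invariant, so they are defined over $K_\Lambda$. Every $a$ that occurs satisfies $|\partial_ja|\le1$, because $\|\nabla_j\|\le1$.

Consider either summand, and a polynomial over $k_\Lambda$ that vanishes at the residues of the vectors $(-\partial_ja)_j$ occurring in it. By \eqref{adapted}, this polynomial in the $x_j$ has spectral radius less than one on the summand, so it is nilpotent on its graded space. Thus $z$ is the only joint eigenvalue on $\gr\mathsf N'$, and it is not a joint eigenvalue on $\gr\mathsf N''$. Counting dimensions, we get
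\[
\gr(\overline E\otimes K_\Lambda)=\gr\mathsf N'\oplus\gr\mathsf N'',\qquad\gr\mathsf N'=\mathfrak M .
\]
On $\gr\mathsf N'$ we have $x_j=z_j$. As the norm takes its nonzero values in $\rho^\ZZ$, this gives $\|x_j-z_j\|\le\rho^{-1}$ on $\mathsf N'$. Therefore $\mathsf N'=\mathsf N(M)$, and its norm is adapted. The map $M\to\mathsf N(M)$ induces the localization map $\gr^VM\to\mathfrak M$.

\emph{Step 4. Comparison of the connections.}
The space $\mathfrak M$ now carries two connections, that of $\mu_Z(M)$ and that of $\Res_{a_Z}(\widehat M)$. Let $R$ be one of the operators $t_i$ or $\partial_{w_l}$. For the first connection, $R$ acts as the covariant derivative along $\xi_R=-\partial_{\tau_i}$ or $\partial_{w_l}$. These vector fields form a frame on $\Lambda$.

By \eqref{taylor}, $R$ also acts on $\mathfrak M$ as $\sum_jc_{Rj}\delta_j+s_R$, where $c_{Rj}$ and $s_R$ are rational functions on $\Lambda$ that do not depend on $M$. Taking commutators with functions gives $\sum_jc_{Rj}\partial_j=\xi_R$. So the two connections differ by a scalar rational $1$-form that does not depend on $M$. This form is closed, because both connections are flat and some $M$ has $\mu_Z(M)\ne0$. It defines $\Lc_Z$.
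\end{proof}

\begin{cor}\label{microdom}
Let $q$ be a quadratic form, and let $\TT M$ denote the Fourier transform of $M\otimes e^q$. Suppose that $\TT M$ and $\TT M_0$ are flat bundles and that $\TT M\preceq\TT M_0$. Then $\mu_Z(M)\preceq\mu_Z(M_0)$ for every nondegenerate $Z$.
\end{cor}

\begin{proof}
Lemma \ref{residual}, Proposition \ref{phase} and (M3) give this domination after tensoring both sides with $e^q\otimes\Lc_Z$, which has rank one.
\end{proof}

\chapter{Holonomic modules on a stratified variety}

Let $X$ be a smooth variety. We first attach a quiver category to any holonomic module on $X$. We then identify this category with $\Hol_\Sc(X)$ for a suitable choice of the module.

\section{Reduction to flat bundles on $\CC^N$}

\begin{thm}\label{reduction}
Let $M_0$ be a holonomic module on $X$. There is a Serre subcategory $\Cc$ of $\Hol(X)$ that contains $M_0$ and has the following properties.
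\begin{enumerate}
\item It is equivalent to $\Conn(E_0)$ for a flat bundle $E_0$ on some $\CC^N$, and so it is a quiver category. The dimension vectors of its objects satisfy the same linear relations as their multiplicity functions.
\item If $m_M$ is an integer combination of multiplicity functions of objects of $\Cc$, then $M$ belongs to $\Cc$.
\item For every $M$ in $\Cc$ and every closed irreducible $Z\subset X$, we have $\mu_Z(M)\preceq\mu_Z(M_0)$.
\end{enumerate}
\end{thm}

\begin{proof}
We begin by writing $X$ as a quotient of an affine variety.

\begin{lem}
There is an affine variety $Y$ and a torsor $\pi:Y\to X$ under the group $G=\mathrm{SL}_r\ltimes\CC^r$, for some $r\ge2$.
\end{lem}

\begin{proof}
A smooth separated variety has an ample family of line bundles. By the theorem of Jouanolou and Thomason \cite[Proposition 4.4]{We}, there is then a torsor $J\to X$ under a vector bundle $\mathcal E$, with $J$ affine. Replace $J$ by its fibre product with the total space of $(\det\mathcal E)^{-1}\oplus\Oc$. We may thus assume that $\mathcal E$ has rank $r\ge2$ and trivial determinant. Let $Y$ be the variety of pairs formed by a point of $J$ and a unimodular frame of $\mathcal E$ at the same point of $X$. It is a $G$-torsor over $X$. It is also an $\mathrm{SL}_r$-torsor over $J$, so it is affine.
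\end{proof}

We return to the proof of the theorem. Embed $Y$ as a closed $G$-stable subvariety of a representation $W_0$. Embed $W_0$ in $W=W_0\oplus\operatorname{Sym}^2W_0$ by $x\mapsto(x,x^2)$, and let $i:Y\to W$ be the composite. In suitable coordinates $x_j,x_{jl}$ on $W$, the image of $W_0$ is defined by the equations
\[
f_{jl}=x_{jl}-x_jx_l=0 .
\]
Let $Z$ be an irreducible subvariety of $W$ on which all the $f_{jl}$ are constant. It projects isomorphically onto a subvariety of $W_0$. Up to constants, the linear forms of $W$ restrict on it to all the polynomials of degree at most two on $W_0$. One of these has a nondegenerate critical point at any given smooth point. So every such $Z$ is nondegenerate.

For $M\in\Hol(X)$, put $M'=i_+\pi^*M$. By descent and Kashiwara's equivalence, this exact functor identifies $\Hol(X)$ with the $G$-equivariant holonomic modules on $W$ that are supported on $Y$. Since $G$ is connected, these form a full subcategory of $\Hol(W)$: a module is equivariant when the action of $\mathfrak g=\operatorname{Lie}G$ by vector fields integrates to an algebraic action of $G$.

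For our group, it is enough that each element of a basis of $\mathfrak g$ acts locally finitely. Indeed, $\mathfrak g$ then acts locally finitely, by the Poincar\'e--Birkhoff--Witt theorem. Moreover every finite-dimensional representation of $\mathfrak g$ integrates, because $\mathrm{SL}_r$ is simply connected and the radical $\CC^r=[\mathfrak g,\CC^r]$ acts nilpotently.

Choose $q$ for $M_0'$ as in Lemma \ref{gauss}, and define $\TT$ as in Corollary \ref{microdom}. Put $E_0=\TT M_0'$ and
\[
\Cc=\{M\in\Hol(X)\ :\ \TT M'\in\Conn(E_0)\}.
\]
This is a Serre subcategory containing $M_0$, and the functor $M\mapsto\TT M'$ embeds it fully faithfully in $\Conn(E_0)$.

We show that this functor is essentially surjective. Since $\TT$ is an equivalence, any object of $\Conn(E_0)$ has the form $\TT M_1$, with $M_1$ holonomic on $W$. The functions $f_{jl}$ and the linear vector fields of $\mathfrak g$ have Bernstein degree at most two, and $\TT$ preserves this degree. They act locally finitely on $M_0'$. By Lemma \ref{quadratic}, they act locally finitely on $M_1$.

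It follows that $M_1$ is $G$-equivariant. It also follows that each $f_{jl}$ takes finitely many values on the support of $M_1$, so every component $Z$ of this support is nondegenerate. By (M2) we have $\mu_Z(M_1)\ne0$, and Corollary \ref{microdom} gives $\mu_Z(M_0')\ne0$. Hence $Z\subset Y$. Thus $M_1\simeq M'$ for some $M\in\Hol(X)$, as required.

The function $m_{M'}$ vanishes on arcs that are not contained in $Y$. On an arc $\gamma$ of $Y$ it equals $m_M(\pi\gamma,\cdot)$, up to a fixed sign. Every arc of $X$ lifts to $Y$ after shrinking the curve and passing to a finite cover. Twisting by $e^q$ only translates the exponents. By Proposition \ref{num}, the functions $m_M$, for $M\in\Hol(X)$, therefore satisfy the same linear relations as the functions $m_{\TT M'}$. With Theorem \ref{flat} this proves (1), and with Proposition \ref{smooth} it proves (2).

Finally, for $Z\subset X$ the subvariety $\pi^{-1}(Z)$ of $W$ is nondegenerate. So (3) follows from Corollary \ref{microdom}, (M4) and Lemma \ref{dom}(1).
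\end{proof}

\section{Irregular stratifications}

\begin{Def}
An \emph{irregular stratification} $\Sc$ of $X$ is given by:
\begin{itemize}
\item finitely many disjoint smooth connected locally closed subvarieties $S$, called the strata, such that for each $d$ the union of the strata of dimension at most $d$ is closed in $X$;
\item for each stratum $S$, a flat bundle $F_S$ on $S$.
\end{itemize}
We denote by $\Hol_\Sc(X)$ the category of holonomic modules whose composition factors all have the form $L(S,F)$, with $S$ a stratum and $F\preceq F_S$ an irreducible flat bundle on $S$.
\end{Def}

The union $|\Sc|$ of the strata may be any closed subvariety, so singular varieties are included. We say that $\Sc'$ \emph{refines} $\Sc$ if $|\Sc'|=|\Sc|$, each stratum $S'$ lies in a stratum $S$, and $F_S|_{S'}\preceq F_{S'}$ whenever $S'$ is open in $S$. In this case $\Hol_\Sc(X)\subset\Hol_{\Sc'}(X)$.

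\begin{Def}\label{whitney}
The irregular stratification $\Sc$ is \emph{Whitney} if every $M$ in $\Hol_\Sc(X)$ satisfies the following two conditions.
\begin{itemize}
\item[(W1)] If $\mu_Z(M)\ne0$, then $Z$ is the closure of a stratum.
\item[(W2)] Let $F$ be a flat bundle on a dense open subset of a stratum $S$. If its inverse image on the conormal bundle is dominated by $\mu_{\overline S}(M)$, then $F\preceq F_S$.
\end{itemize}
\end{Def}

\noindent\textbf{Examples.}
\begin{itemize}
\item The single stratum $X$, with any flat bundle, is Whitney.
\item On a curve, $\Sc$ is Whitney as soon as $F_S\ne0$ for each stratum that is a point.
\item Stratify $\CC^2$ by the normal crossing, and put $e^{1/x_2}$ on the open stratum. The minimal extension of $x_1^{1/2}e^{1/x_2}$ then belongs to $\Hol_\Sc$. So (W2) forces the bundle on $\{0\}\times\CC^*$ to dominate $e^{1/x_2}$.
\end{itemize}

\begin{thm}\label{refine}
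Every irregular stratification $\Sc$ has a Whitney refinement $\Sc'$, and $\Hol_{\Sc'}(X)$ is contained in a category $\Cc$ as in Theorem \ref{reduction}.
\end{thm}

\begin{proof}
We construct the strata by descending induction on their dimension $d$. Suppose that those of dimension greater than $d$ have been chosen. Suppose also that we have a module $M^{(d)}$, and that:
\begin{itemize}
\item the complement $X_d$ of the chosen strata in $|\Sc|$ is closed, of dimension at most $d$;
\item $X_d$ contains every $Z$ with $\dim Z\le d$ and $\mu_Z(M^{(d)})\ne0$.
\end{itemize}
We start with $d=\dim|\Sc|$ and $M^{(d)}=0$.

In each component of $X_d$ of dimension $d$, choose a dense smooth affine subset $S'$ which is open in $X_d$ and lies in one stratum $S$ of $\Sc$. By (M1), only finitely many $Z$ have $\mu_Z(M^{(d)})\ne0$. We require $S'$ to avoid those of dimension less than $d$. After shrinking $S'$, there is a finite \'etale cover $p:S''\to S'$ with a lift $s$ to the open subset of the conormal bundle on which $\mu_{\overline{S'}}(M^{(d)})$ is defined. Put
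\[
F_{S'}=\Oc\ \oplus\ F_S|_{S'}\ \oplus\ p_*s^*\mu_{\overline{S'}}(M^{(d)}).
\]
By Lemma \ref{dom}(3), there are finitely many objects of $\Conn(F_{S'})$ whose multiplicity functions generate those of all its objects. Let $F^+_{S'}$ be their direct sum. The inclusion $j:S'\to X$ is an affine morphism, so $j_+F^+_{S'}$ is a holonomic module. Put
\[
M^{(d-1)}=M^{(d)}\oplus\bigoplus_{S'}j_+F^+_{S'},\qquad X_{d-1}=X_d\setminus\bigcup S'.
\]
If $\mu_Z(j_+F^+_{S'})\ne0$ and $\dim Z<d$, then (M1) shows that $Z$ lies in $\overline{S'}\setminus S'$, hence in $X_{d-1}$. So the induction continues. It ends with a refinement $\Sc'$ and a module $M_0=M^{(-1)}$.

Let $\Cc$ be the category attached to $M_0$ by Theorem \ref{reduction}. For a flat bundle $F$ on $S'$, the function $m_{j_+F}$ is, up to a fixed sign, the extension of $m_F$ by zero. By property (2), $j_+F$ lies in $\Cc$ whenever $F\preceq F_{S'}$, and so does its submodule $L(S',F)$. Hence $\Hol_{\Sc'}(X)\subset\Cc$. By property (3), it now suffices to check (W1) and (W2) for $M_0$.

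Let $\dim Z=d$. The strata of smaller dimension contribute nothing to $\mu_Z(M_0)$. So if $\mu_Z(M_0)\ne0$, then $Z$ is a component of $X_d$, which gives (W1). For $Z=\overline{S'}$, the bundle $\mu_Z(M_0)$ is the sum of $\mu_Z(M^{(d)})$ and of the inverse image of $F^+_{S'}$. If $F$ is as in (W2), restricting along $s$ gives
\[
p^*F\preceq s^*\mu_Z(M^{(d)})\oplus p^*F^+_{S'} .
\]
Every arc of $S'$ lifts to $S''$ after a finite cover. The exponents of a direct image under $p$ include the exponents along each lift. Therefore $F\preceq F_{S'}$.
\end{proof}

\begin{thm}\label{final}
If $\Sc$ is Whitney, then $\Hol_\Sc(X)$ is one of the categories $\Cc$ of Theorem \ref{reduction}. In particular it is a quiver category.
\end{thm}

\begin{proof}
By Theorem \ref{refine} and Theorem \ref{reduction}(1), the multiplicity functions of the objects of $\Hol_\Sc(X)$ generate a finitely generated group. Choose finitely many objects whose functions generate it, and let $M_0$ be their direct sum. Let $\Cc$ be the category attached to $M_0$. By property (2), it contains $\Hol_\Sc(X)$.

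Conversely, let $M$ be a simple object of $\Cc$. It is the minimal extension of a flat bundle $F$ on a dense open subset of its support $Z$. By (M2) and property (3), the inverse image of $F$ is dominated by $\mu_Z(M_0)$. By (W1) and (W2), $Z$ is the closure of a stratum $S$, and $F\preceq F_S$.

It remains to extend $F$ to all of $S$. Near $S$, the module $M$ is the direct image of the minimal extension $M_S$ of $F$ to $S$. Since $F_S$ is a flat bundle on all of $S$, the bundle $F$ has no nonzero exponent along arcs with centre in $S$. By (R), $M_S^{\rm an}$ is regular.

Suppose that $M_S$ is not a flat bundle. Then $\Ch M$ contains $T^*_{Z_1}X$ for some $Z_1\subsetneq Z$ that meets $S$. By (M1), $\mu_{Z_1}(M)\ne0$, and so $\mu_{Z_1}(M_0)\ne0$. By (W1), $Z_1$ is the closure of a stratum of dimension less than $\dim S$. Such a closure cannot meet $S$, a contradiction.

Thus $M_S$ is a flat bundle. It is dominated by $F_S$ by Lemma \ref{dom}(1), and $M=L(S,M_S)$ belongs to $\Hol_\Sc(X)$. The two Serre subcategories have the same simple objects, so they are equal.
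\end{proof}

Theorems \ref{refine} and \ref{final} together prove Theorem \ref{main}.

\chapter{Applications to perverse sheaves and to moduli}

We first check that the theorem contains the regular case, and then draw its consequences for moduli.

\section{Perverse sheaves}

We do not claim the existence of quivers for perverse sheaves as new; compare \cite{GMV}. The point of the next statement is that regular modules require no refinement and no auxiliary irregular modules.

\begin{cor}
The following are quiver categories:
\begin{enumerate}
\item the perverse sheaves that are constructible for an algebraic Whitney stratification, in the usual sense, of a closed subvariety of $X$;
\item the perverse sheaves on $X$ whose characteristic variety lies in a given closed conic algebraic Lagrangian subvariety $\Lambda$ of $T^*X$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Put $F_S=\Oc$ for all $S$. By the Riemann--Hilbert correspondence, the category is $\Hol_\Sc(X)$. The characteristic varieties of its objects lie in the union of the conormal bundles of the strata, so (M1) gives (W1). Property (M5) gives (W2).

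(2) The multiplicity function of a regular module depends linearly on its characteristic cycle. So finitely many objects suffice to generate the group of these functions. Let $M_0$ be their sum. The category $\Cc$ of Theorem \ref{reduction} contains all the regular modules with characteristic variety in $\Lambda$. Conversely, a simple object $M$ of $\Cc$ is regular, by property (3), (M2) and (M5). Then (M1) and property (3) give $\Ch M\subset\Ch M_0$.
\end{proof}

This applies to all quasi-projective toric varieties, singular or not, and to all complex hyperplane arrangements. In the cases treated in \cite{Du}, the quivers found there are much smaller than ours.

\medskip\noindent\textbf{Example.}
For $X=\CC$, stratified by the origin, one can work directly on $W=X$, with $q=x^2/2$. Let $M_0$ be the sum of $\Oc$ and of the Dirac module at the origin. Then $\TT M_0=e^{-y^2/2}\oplus\Oc$. By Propositions \ref{num} and \ref{smooth}, $\TT$ sends the regular modules that are smooth outside the origin into $\Conn(\TT M_0)$. By Lemma \ref{quadratic}, applied to $x\partial_x$, it reaches every object. This explains the example of Chapter 2.

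\section{Moduli}

\begin{cor}
Let $m$ be the multiplicity function of a holonomic module on a smooth variety $X$. There is an affine scheme $\mathcal R_m$ of finite type over $\ZZ$, with an action of a product $G_m$ of general linear groups, such that:
\begin{enumerate}
\item the groupoid of all holonomic modules $M$ with $m_M=m$ is equivalent to the action groupoid of $G_m(\CC)$ on $\mathcal R_m(\CC)$;
\item the isomorphism classes of the semisimple ones are in bijection with the complex points of an affine scheme of finite type over $\QQ$;
\item up to isomorphism, only finitely many of these modules satisfy $\operatorname{Ext}^1(M,M)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{reduction} to one module $M_0$ with $m_{M_0}=m$, and let $d$ be its dimension vector. By properties (1) and (2), the modules with $m_M=m$ are exactly the objects of $\Cc$ with dimension vector $d$. Let $\mathcal R_m$ be the scheme of matrices of these sizes that satisfy the relations, and let $G_m$ be the group of changes of basis. This gives (1).

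Since $\Cc$ is a Serre subcategory, semisimplicity and $\operatorname{Ext}^1$ can be computed in it. The semisimple representations are the closed orbits \cite{Ki}, hence the points of the invariant-theoretic quotient. This gives (2). A representation without self-extensions has an open orbit \cite{Ga}, and there are finitely many open orbits. This gives (3).
\end{proof}

The quotient in (2) is a wild character variety for holonomic modules with arbitrary support and singularities. Our statement concerns its complex points. We do not compare its scheme structure with those of the moduli spaces of \cite{PT,La,LP}, in the cases where the latter are defined.

\newpage
\section*{Summary}

We classify algebraic holonomic $\Dc$-modules, with arbitrary irregular singularities and in any dimension, by finite linear algebra data. Every stratification equipped with exponential factors has a refinement for which the corresponding abelian category of holonomic modules is the category of representations of a finite quiver, with integer relations of degree at most two. The proof embeds the problem in a Weyl algebra and applies a Gaussian Fourier transform, which turns the modules into flat bundles on an affine space. A stationary phase formula identifies the image, and canonical Stokes decompositions along finitely many curves give the quiver. It follows that the semisimple holonomic modules with given multiplicities are the points of an affine variety.

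\end{document}
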